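\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\E}{\mathbb E}
\newcommand{\tE}{\widetilde{\mathbb E}}
\newcommand{\tX}{\widetilde X}
\newcommand{\DD}{\mathbb D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cC}{\mathcal C}
\newcommand{\x}{\mathbf x}
\newcommand{\y}{\mathbf y}
\newcommand{\bk}{\mathbf k}
\newcommand{\sU}{\mathsf U}
\newcommand{\se}{\mathsf e}
\newcommand{\sq}{\mathsf q}
\newcommand{\D}{\mathrm D}
\newcommand{\ii}{\mathrm i}
\newcommand{\dd}{\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\im}{Im}
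\DeclareMathOperator{\re}{Re}

\title{\bf The Optimal Local Law for Random Matrices\\ with Correlation Length up to $\sqrt N$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We study real symmetric and complex Hermitian $N\times N$ random matrices whose entries may depend on each other over distances up to $L$. The covariance has to be flat and nondegenerate, but no decay or summability is assumed within the range $L$. For $L\le N^{1/2-\eps}$ we prove that in the bulk the resolvent follows the Matrix Dyson Equation down to the scale $\eta=N^{-1+\eps}$. The error is $(N\eta)^{-1/2}+L/\sqrt N$ for matrix elements and $(N\eta)^{-1}+L^2/N$ for the normalized trace. We show that both errors, and the exponent $1/2$, are optimal.
\end{abstract}
{\bf AMS Subject Classification:} 60B20, 15B52.

\section{Introduction}

A local law says that the resolvent $G(z)=(H-z)^{-1}$ of a large random matrix stays close to a deterministic matrix as long as $\eta=\im z$ exceeds the eigenvalue spacing. It controls eigenvalues and eigenvectors on the finest scale, and it is the main input for proofs of Wigner--Dyson--Mehta universality. This paper asks how much dependence among the entries a local law can tolerate.

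For a correlated matrix $H=A+W$ with $A=\E H$, the deterministic approximation solves the \emph{Matrix Dyson Equation} (MDE)
\begin{equation}\label{MDE}
-M^{-1}=z-A+\cS[M],\qquad \cS[R]:=\E\,WRW,\qquad \im M>0 .
\end{equation}
Ajanki, Erd\H os and Kr\"uger \cite{AEK} proved that in the bulk $G-M$ is of order $(N\eta)^{-1/2}$ entrywise and $(N\eta)^{-1}$ on average. Their correlations decay faster than any power of the distance, so the correlation length is $N^{o(1)}$. A finite range model was treated at the same time by Che \cite{Che}. Erd\H os, Kr\"uger and Schr\"oder \cite{EKS} allowed polynomial decay. Erd\H os, Henheik and Riabov \cite{EHR} obtained the optimal local law in all spectral regimes; see also \cite{EL}. These later works require summable cumulants of all orders. In addition, \cite{EHR,EL} let each entry depend on at most $N^{1/2-\mu}$ others. For entries that are dependent up to distance $L$, the second condition means $L\ll N^{1/4}$, and the first makes the dependence weak on most of that range. For general dependence without summability we only know of results on much coarser scales, such as \cite{BvH,BDM}.

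We determine the exponent of the largest admissible correlation length, and the size of the error below it. If the entries decorrelate beyond distance $L\le N^{1/2-\eps}$, then, whatever their dependence at shorter distances,
\[
|\x^*(G-M)\y|\prec \frac1{\sqrt{N\eta}}+\frac L{\sqrt N},\qquad
\Big|\frac1N\Tr(G-M)\Big|\prec\frac1{N\eta}+\frac{L^2}N .
\]
Each entry may thus be strongly dependent on $N^{1-2\eps}$ others. Neither $L$-dependent term can be improved, and for $L\ge c\sqrt N$ the MDE can fail on the global scale. For $L=N^{o(1)}$ we recover both bounds of \cite{AEK}.

The proof alternates two steps on a decreasing sequence of scales. We add a small Gaussian component and follow the resolvent along characteristics, as in \cite{vSW}. Then we remove this component by a comparison argument. This is the zigzag strategy of \cite{CEH,EHR}, and the use of a priori bounds from the previous scale goes back to \cite{KY}. The usual comparison measures an $L\times L$ block $X$ of $W$ by the sum of the moduli of its entries, which is $L^2/\sqrt N$. To reach the true threshold we must use its Hilbert--Schmidt norm $L/\sqrt N$ instead. For this we prove, together with the local law, that
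\begin{equation}\label{key}
\min_{s\in\mathbb R}\big\||G|^{1/2}(X-s)|G|^{1/2}\big\|_2\prec\|X\|_2 .
\end{equation}
Two-resolvent estimates of this kind are known for independent entries and under summability assumptions \cite{CEH,ER,EHR2}, with $s$ computed from $M$. Here two new difficulties arise. First, $M$ is too inaccurate to determine $s$, and $s$ may be much larger than $\eta$, so a single block is not a small perturbation. We leave $s$ random, integrate all observables over the energy, and remove $s$ by a change of variables. Second, we need \eqref{key} for the blocks of $W$ itself. Deleting any group of blocks leaves new dependent blocks on its boundary, so we treat all blocks simultaneously by an induction in $\eta$.

Our result does not contain all earlier ones. Like \cite{EHR}, we assume a nondegenerate covariance (fullness), which \cite{AEK,EKS} need only for universality. We work only in the bulk, and we do not treat the range between $N^{1/2-\eps}$ and $o(\sqrt N)$.

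Section~\ref{sec:results} states the results. Section~\ref{sec:LL} derives the local law from three propositions, which are proved in Sections~\ref{sec:apriori}--\ref{sec:zig}. Section~\ref{sec:cor} contains the corollaries and the examples that show optimality. Two general lemmas are in the appendix.

\section{Main results}\label{sec:results}

We write $\av R=N^{-1}\Tr R$, and $\|R\|$, $\|R\|_1$, $\|R\|_2$ for the operator, trace and Hilbert--Schmidt norms, all unnormalized. The symbols $\x,\y$ denote deterministic unit vectors, and $z=E+\ii\eta$. A quantity is \emph{negligible} if it is $O(N^{-D})$ for every $D$. An event has \emph{very high probability} if its complement has negligible probability. We write $X\prec Y$ if $X\le N^\xi Y$ with very high probability for every fixed $\xi>0$. Our observables are Lipschitz in $z$ with constants $N^{O(1)}$. By a union bound, estimates that hold uniformly in $z$ therefore also hold simultaneously.

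\subsection{The Matrix Dyson Equation}

Let $H=A+W$ be real symmetric ($\beta=1$) or complex Hermitian ($\beta=2$), with $\E W=0$. Its covariance $\Sigma$ is the quadratic form $R\mapsto\E(\Tr WR)^2$ on self-adjoint matrices of the same class. Let $\sU$ be a GOE or GUE matrix with covariance $\Sigma_\sU(R)=\frac2{\beta N}\Tr R^2$, so that $\E\,\sU R\sU=\av R+\frac{2-\beta}NR^T$. We assume, for constants $c_0,C_0>0$:
\begin{itemize}
\item[\bf A1] \emph{Boundedness and flatness:} $\|A\|\le C_0$, and $\E|\x^*W\y|^2\le C_0/N$ for all $\x,\y$.
\item[\bf A2] \emph{Fullness:} $\Sigma\ge c_0\Sigma_\sU$.
\end{itemize}
Then $c_0\av R\le\cS[R]\le C_0\av R$ for $R\ge0$. For $0\le u\le c_0$ let $M_u$ solve \eqref{MDE} with $\cS$ replaced by the positivity preserving map $\cS-u\av{\,\cdot\,}$. Put $m_u=\av{M_u}$ and $M=M_0$. By \cite{HRS} the solution exists and is unique, even when $z$ is a matrix with $\im z>0$. It is holomorphic in $z$ and bounded by $\|(\im z)^{-1}\|$. By \cite[Propositions 2.1, 2.2]{AEK}, $m_u$ is the Stieltjes transform of a compactly supported probability measure, and $\rho:=\pi^{-1}\im m_0$ is uniformly H\"older continuous up to the real line. Uniqueness gives
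\begin{equation}\label{subord}
M_u(z)=M_{u+t}\big(z+t\,m_u(z)\big),\qquad u+t\le c_0 .
\end{equation}

\begin{proposition}[Regularity in the bulk]\label{prop:MDE}
Let $\rho(E_0)\ge\kappa>0$. There are $r_0,c,C>0$, depending only on $\kappa,c_0,C_0$, such that for $0\le u\le r_0$ the function $M_u$ extends holomorphically from the upper half plane to $|z-E_0|<4r_0$, with $\|M_u\|\le C$ and $\im m_u\ge c$.
\end{proposition}

\subsection{Random matrices with correlations}

We partition $\{1,\dots,N\}$ into at most $C_0N/L$ blocks of size at most $L$. The blocks carry a reflexive symmetric relation $\sim$, and each block is related to at most $N^{o(1)}$ blocks. For an unordered pair of blocks $k=\{I,J\}$, let $X_k$ be the matrix that agrees with $W$ on $(I\times J)\cup(J\times I)$ and vanishes elsewhere. We write $\{I,J\}\sim\{I',J'\}$ if, for some ordering, $I\sim I'$ and $J\sim J'$.
\begin{itemize}
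\item[\bf B1] \emph{Moments:} $\E|\sqrt N\,W_{xy}|^p\le C_p$ for all $x,y$ and $p$.
\item[\bf B2] \emph{Decorrelation beyond the scale $L$:} if no element of $P$ is related to an element of $P'$, then for all smooth $f,g$ and all $D$,
\begin{equation}\label{decor}
\big|\mathrm{Cov}\big(f((X_k)_{k\in P}),\,g((X_k)_{k\in P'})\big)\big|\le C_DN^{-D}\|\nabla f\|_\infty\|\nabla g\|_\infty .
\end{equation}
\end{itemize}
The basic example is a matrix in which symmetric sets of entries at distance greater than $L$ are independent. There the blocks are intervals, and neighbouring intervals are related. The matrices of \cite{AEK} are the case $L=1$: relate $x$ and $y$ if $d(x,y)\le N^{\eps_N}$, with $\eps_N\to0$ slowly enough. They satisfy {\bf A1} by \cite[Lemma 3.1]{AEK}.

In the next theorem and in the three corollaries we assume {\bf A1}, {\bf A2}, {\bf B1}, {\bf B2} and $L\le N^{1/2-\eps_0}$, and we fix $\eps_0,\eps,\kappa>0$.

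\begin{theorem}[Local law]\label{thm:main}
Simultaneously for all $z$ with $\rho(z)\ge\kappa$ and $\eta\ge N^{-1+\eps}$,
\begin{equation}\label{main}
|\x^*(G-M)\y|\prec\frac1{\sqrt{N\eta}}+\frac L{\sqrt N},\qquad
|\av{G-M}|\prec\frac1{N\eta}+\frac{L^2}N .
\end{equation}
\end{theorem}

The $\eta$-dependent terms are already optimal for the GOE. The next result shows that the other terms are optimal too. Here $m$ is the Stieltjes transform of the semicircle law.

\begin{theorem}[Optimality]\label{thm:opt}
Let $L$ be a power of two that divides $N$. In each case below there is a real symmetric $H$ with $A=0$ and $\Sigma=\Sigma_\sU$ that satisfies {\bf B1}, {\bf B2} and has the stated property.
\begin{itemize}
\item[(i)] If $L\ge c\sqrt N$, then with probability at least $3/4$ at least half of the eigenvalues of $H$ are zero.
\item[(ii)] If $1\ll L\le N^{1/2-\eps_0}$ and $z$ is fixed, there are $\x,\y$ and $c>0$ such that
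\[
\mathbb P\Big[|\x^*(G-M)\y|\ge\frac{cL}{\sqrt N}\Big]\ge\frac1{12L^2},\qquad
\E\av{G-M}=\frac{L^2}N\big(m(z)^3m'(z)+o(1)\big).
\]
\end{itemize}
\end{theorem}

Let $\lambda_1\le\dots\le\lambda_N$ be the eigenvalues of $H$, with normalized eigenvectors $\mathbf u_i$.

\begin{corollary}[Delocalization]\label{cor:deloc}
We have $\max\{|\x^*\mathbf u_i|:\rho(\lambda_i)\ge\kappa\}\prec N^{-1/2}$.
\end{corollary}

\begin{corollary}[Rigidity]\label{cor:rig}
Let $i(E)=\lceil N\int_{-\infty}^E\rho\rceil$. Then $|\lambda_{i(E)}-E|\prec L^2/N$ whenever $\rho(E)\ge\kappa$.
\end{corollary}

\begin{corollary}[Bulk universality]\label{cor:univ}
Let $\rho(E_0)\ge\kappa$ and $O\in C_c^\infty(\mathbb R^p)$. The expectation of
\[
\sum_{i_1,\dots,i_p\ \mathrm{distinct}}O\big(N\rho(E_0)(\lambda_{i_1}-E_0),\dots,N\rho(E_0)(\lambda_{i_p}-E_0)\big)
\]
differs by $O(N^{-c})$, for some $c>0$, from the same quantity for $\sU$ at energy $0$.
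\end{corollary}

\section{Local law for random matrices with correlations}\label{sec:LL}

The proof uses only the following consequence of {\bf B1} and {\bf B2}, which does not refer to a basis.
\begin{itemize}
\item[\bf C] We have $W=\sum_{k=1}^nX_k$ with $n\le N^2$ centered matrices of the same symmetry class. The labels carry a reflexive symmetric relation for which \eqref{decor} holds, and each set $\mathcal N(k)=\{l:l\sim k\}$ has at most $\Delta=N^{o(1)}$ elements. For some $N^{-1/2}\le\theta\le N^{-\eps_0}$,
\begin{equation}\label{C}
\E\|X_k\|_2^p\le C_p\theta^p,\qquad\sum_k\E|\x^*X_k\y|^2\le\frac\Delta N,\qquad\sum_k\E|\Tr X_kR|^2\le\Delta\theta^2\|R\|_2^2 .
\end{equation}
\end{itemize}
The third moments of $W$ enter through
\[
\chi:=\sup_{\|R_i\|\le1}|\E\av{WR_1WR_2WR_3}| .
\]

\begin{theorem}\label{thm:gen}
Assume {\bf A1}, {\bf A2} and {\bf C}. If $\rho(z)\ge\kappa$ and $\eta\ge N^{-1+\eps}$, then
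\[
|\x^*(G-M)\y|\prec(N\eta)^{-1/2}+\theta,\qquad|\av{G-M}|\prec(N\eta)^{-1}+\theta^2+\chi .
\]
\end{theorem}

\begin{lemma}\label{lem:blocks}
Assumptions {\bf A1}, {\bf B1}, {\bf B2} imply {\bf C} with $\theta=L/\sqrt N$, and $\chi\prec\theta^2$.
\end{lemma}

Together these give Theorem~\ref{thm:main}. The lemma is proved at the end of this section.

We first record some consequences of {\bf C}. By truncation, \eqref{decor} extends to functions whose values and gradients are bounded by a power of $N+\sum_k\|X_k\|_2$, with a negligible right hand side. Call a tuple $\bk=(k_1,\dots,k_d)$ \emph{connected} if its entries span a connected graph. For fixed $d$, each label lies in $N^{o(1)}$ connected tuples. The joint cumulant of $X_{k_1},\dots,X_{k_d}$ is negligible unless $\bk$ is connected. In particular $\|\Sigma\|\prec\theta^2$. Put
\[
\nu_k:=(\|X_k\|_2^2+\theta^2/n)^{1/2},\qquad\text{so that}\qquad\nu_k\prec\theta,\quad\sum_k\E\nu_k^2\prec N .
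\]
Summing over connected triples gives $\chi\prec\theta$. We write $(\tX_k)$ for a copy of the family $(X_k)$ that is independent of everything else, and $\tE$ for the expectation over such copies.

\subsection{The induction}

Fix $E_0$ with $\rho(E_0)\ge\kappa/2$, and let $r_0$ be as in Proposition~\ref{prop:MDE}. We may assume $\eps\le\min(\eps_0,1/2)$. For a small $\delta>0$ put
\[
\ell:=N^\delta,\qquad\eta_j:=\ell^{-j},\qquad\gamma:=\frac1{N\eta},\qquad\psi:=\theta+\sqrt\gamma .
\]
We only consider $j$ with $\eta_j\ge N^{-1+\eps/2}$. In expressions $\ell^C$ the exponent is an absolute constant. We take $\delta$ so small that $\ell^C\psi\le N^{-\eps/8}$ for every exponent that occurs.

The induction runs over the family of matrices
\begin{equation}\label{family}
H(a,u,Q):=A+\sqrt{1-a}\sum_{k\notin Q}X_k+\Gamma_{a,u},\qquad0\le a\le1,\quad0\le u\le c_0a .
\end{equation}
Here $Q$ is a set of labels, and $\Gamma_{a,u}$ is an independent centered Gaussian matrix with covariance $a\Sigma-u\Sigma_\sU\ge0$. For $0<\varrho<1$ set
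\begin{align*}
\cH^\varrho&:=\{H(a,u,Q):a\le\varrho\ell^{-1/2},\ |Q|\le\varrho\Delta\log N\},\\
\DD_j^\varrho&:=\{z:|E-E_0|\le\varrho r_0,\ (1-\varrho)\eta_j\le\eta\le\varrho r_0\}.
\end{align*}

Let $G$ be the resolvent of $H(a,u,Q)$, and let $K:=\im G=\eta|G|^2$. For a self-adjoint $Z$ define
\[
s(Z)=s(Z,z):=\frac{\Tr ZK}{\Tr K},\qquad Z^\circ:=Z-s(Z),\qquad Z^\bullet:=\av KZ^\circ=\av KZ-\av{ZK}.
\]
We follow six quantities:
\begin{align*}
\Lambda&:=\av G-m_u,&\Lambda_{\x\y}&:=\x^*(G-M_u)\y,\\
\Xi_Z&:=\sqrt{\eta/N}\,\Tr Z^\bullet G^2,&\Phi_Z&:=\Tr Z^\bullet KZ^\bullet K',\\
\Omega&:=\frac1N\sum_k\tE|\Tr\tX_kG|^2,&\cT&:=\eta\sum_{\bk\ \mathrm{connected}}\tE\av{\tX_{k_1}^\bullet G\tX_{k_2}^\bullet G\tX_{k_3}^\bullet G^2}.
\end{align*}
Here $Z$ is deterministic with $\|Z\|_2\le1$, and $K':=\im G(E+\ii\eta')$ with $\eta\le\eta'\le\varrho r_0$. The quantities $\Xi$ and $\Phi$ give \eqref{key}. The quantities $\Omega$ and $\cT$ give the sharp averaged law. For absolute constants $C_1\ll C_2\ll C_3$ consider the bounds
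\begin{subequations}\label{P}
\begin{gather}
|\Xi_Z|\prec\ell^3,\qquad|\Lambda|\prec\ell^{C_1}\psi,\qquad|\Lambda_{\x\y}|\prec\ell^{C_2}\psi,\qquad|\cT|\prec\ell^{C_2}(\chi+\psi^2),\label{Pa}\\
\Omega\prec\ell^{C_2}\psi^2,\label{Pb}\\
\Phi_Z\prec\ell^7,\qquad|\Lambda|\prec\ell^{C_3}(\chi+\psi^2).\label{Pc}
\end{gather}
\end{subequations}
A bound \emph{holds at level $j$} if, for every fixed $\varrho<1$, it holds uniformly on $\cH^\varrho\times\DD_j^\varrho$. We may therefore enlarge $\varrho$ when we use such a bound, and we do so without comment. An exponent written as $C$ never depends on $C_1,C_2,C_3$.

\begin{proposition}[Global scale]\label{prop:global}
The bounds \eqref{P} hold at level $1$. Moreover, for all matrices \eqref{family} with $|Q|\le\Delta\log N$, for bounded $E$ and for $c\eta_1\le\eta\le N^3$,
\begin{equation}\label{global}
|\Lambda_{\x\y}|\prec\ell^C\theta,\qquad(1+\eta)|\Lambda|\prec\ell^C(\chi+\theta^2).
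\end{equation}
\end{proposition}

In the next two propositions we assume \eqref{P} at level $j$. We put $t:=\eta_j/c$, with $c$ from Proposition~\ref{prop:MDE}. For $H=H(a,u,Q)\in\cH^\varrho$ we write $H^+:=H(a+t/c_0,u,Q)$.

\begin{proposition}[Adding a Gaussian component]\label{prop:zig}
The matrix $H^+$ satisfies all bounds in \eqref{P} on $\DD_{j+1}^\varrho$, except possibly the one on $\Phi_Z$. It satisfies this one too if \eqref{Pa} holds at level $j+1$.
\end{proposition}

\begin{proposition}[Removing it]\label{prop:zag}
Let $\varrho<\varrho'<1$, and fix $\eta$ with $(1-\varrho)\eta_{j+1}\le\eta\le\eta_j$. Suppose $|\varphi|\prec\Psi_0$ for $H^+$ and $|E-E_0|\le\varrho'r_0$. Then $|\varphi|\prec\Psi_0+\ell^C\Psi$ for $H$ and $|E-E_0|\le\varrho r_0$ in the following cases.
\begin{itemize}
\item[(i)] $\varphi$ is one of $\Lambda,\Lambda_{\x\y},\Xi_Z,\Phi_Z,\cT/\theta$, and $\Psi=\psi$.
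\item[(ii)] $\varphi=\Omega$ and $\Psi=\Psi_1^{1/2}\psi$, provided $\Omega\prec\Psi_1$ at level $j+1$, where $\psi^2\le\Psi_1\le\ell^C$.
\item[(iii)] $\varphi=\Lambda$ and $\Psi=\ell^{C_2}(\chi+\psi^2)$, provided \eqref{Pa} and \eqref{Pb} hold at level $j+1$.
\end{itemize}
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:gen}]
Assume \eqref{P} at level $j$. Proposition~\ref{prop:zig} and case (i) of Proposition~\ref{prop:zag} give \eqref{Pa} at level $j+1$.

Next, $\Omega\le\Delta\av{|G|}^2\prec\ell^C$ at level $j+1$, by \eqref{C} and Lemma~\ref{lem:apriori} below. If $\Omega\prec\Theta\ell^{C_2}\psi^2$ at this level, then case (ii) improves $\Theta$ to $1+\ell^{C-C_2/2}\sqrt\Theta\le1+\sqrt\Theta$. Repeating this a bounded but arbitrary number of times gives \eqref{Pb}.

Finally, the last assertion of Proposition~\ref{prop:zig} and cases (i), (iii) give \eqref{Pc}. The exponents in \eqref{P} do not change from one level to the next, and there are at most $1/\delta$ levels. So \eqref{P} holds down to $\eta=N^{-1+\eps}$ for $H=H(0,0,\emptyset)$.

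Now let $\rho(z)\ge\kappa$. If $\eta\ge\eta_1$ we use \eqref{global}. Otherwise $\rho(E)\ge\kappa/2$, and we take $E_0=E$. Since $\delta$ is arbitrarily small, the theorem follows.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:blocks}]
The first bound in \eqref{C} follows from {\bf B1}. For the second, let $\x_I$ be the restriction of $\x$ to $I$. By {\bf A1},
\[
\sum_k\E|\x^*X_k\y|^2\le2\sum_{I,J}\E|\x_I^*W\y_J|^2\le2C_0/N .
\]
The third follows from Cauchy--Schwarz, because the $X_k$ have disjoint supports.

To bound $\chi$, let $I^+$ be the union of the blocks within two steps of $I$. The matrices in a connected triple with $k_1=\{I,J\}$ are supported on $(I^+\times J^+)\cup(J^+\times I^+)$. There are $N^{1+o(1)}/L$ pairs with $I^+\cap J^+\ne\emptyset$, and they contribute $O_\prec(\theta^3/L)$. For any other pair, each of the three matrices exchanges $I^+$ and $J^+$. Since three is odd, one of the $R_i$ must also connect $I^+$ with $J^+$. By Cauchy--Schwarz these pairs contribute at most
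\[
\frac{N^{o(1)}\theta^3}N\sum_i\sum_{I,J}\|(R_i)_{I^+J^+}\|_2\prec\frac{\theta^3}N\cdot\frac NL\cdot\sqrt N=\theta^2 .\qedhere
\]
\end{proof}

\section{The Matrix Dyson Equation and a priori bounds}\label{sec:apriori}

\begin{proof}[Proof of Proposition~\ref{prop:MDE}]
We follow Biane's argument \cite{Bi}. Let $\mu$ be the measure with Stieltjes transform $m_{c_0}$, and put $\omega_0=E_0+c_0m_0(E_0+\ii0)$. Then $\im\omega_0\ge\pi c_0\kappa$, and $\omega_0-c_0m_{c_0}(\omega_0)=E_0$ by \eqref{subord}. The imaginary part of this identity says $c_0\int|x-\omega_0|^{-2}\dd\mu=1$. Hence, by Jensen's inequality,
\[
\re\big(1-c_0m_{c_0}'(\omega_0)\big)=2c_0(\im\omega_0)^2\int\frac{\dd\mu(x)}{|x-\omega_0|^4}\ge\frac{2(\im\omega_0)^2}{c_0}.
\]
So for $(z,u)$ in a neighbourhood of $(E_0,0)$ of fixed size, the equation $\omega-(c_0-u)m_{c_0}(\omega)=z$ has a holomorphic solution $\omega_u(z)$ near $\omega_0$. For $\im z>0$ uniqueness gives $M_u(z)=M_{c_0}(\omega_u(z))$. This is the required extension.
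\end{proof}

Define the Hilbert norm $\|Z\|_z:=\||G|^{1/2}Z|G|^{1/2}\|_2$. In this norm $\|1\|_z^2=\Tr K/\eta$, and $s(Z)$ is the orthogonal projection of $Z$ onto the constants. Thus
\begin{equation}\label{pyth}
[Z]_z:=\|Z^\circ\|_z=\min_{s}\|Z-s\|_z,\qquad\|Z\|_z^2=[Z]_z^2+s(Z)^2\|1\|_z^2 .
\end{equation}
We shall use the elementary bounds
\begin{equation}\label{elem}
|\Tr ZG^q|\le\eta^{2-q}\|Z\|_z\|1\|_z\quad(q\ge2),\qquad
|\nabla_zs(Z)|\le\frac{|\Tr Z^\circ G^2|}{\Tr K}\le\frac{[Z]_z}{\sqrt{\eta\Tr K}} .
\end{equation}
For $\eta\le\eta'$ we also have
\begin{equation}\label{mono}
|G(E+\ii\eta')|\le|G(E+\ii\eta)|\le\frac{\eta'}\eta|G(E+\ii\eta')|,\qquad K(E+\ii\eta)\ge\frac\eta{\eta'}K(E+\ii\eta').
\end{equation}

Suppose \eqref{Pa} holds at level $j$. Then $\av K\asymp1$ with very high probability, and \eqref{elem} gives $|\nabla_zs(Z)|\prec\ell^3(N\eta)^{-1/2}$ for $\|Z\|_2\le1$. Integration along a segment yields
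\begin{equation}\label{holder}
|s(Z,z)-s(Z,w)|\prec\ell^3\sqrt{\im w/N}\qquad\text{for }z,w\in\DD_j^\varrho\text{ with }|z-w|\le C\im w .
\end{equation}

\begin{lemma}[A priori bounds]\label{lem:apriori}
Assume \eqref{P} at level $j$. Then at level $j+1$, for deterministic self-adjoint $Z$ and for $k\notin Q$,
\begin{gather}
\av K^{-1}+\av{|G|}+\x^*|G|\x\prec\ell^C,\qquad[Z]_z+\sqrt N\,|s(Z)|\prec\ell^C\|Z\|_2,\label{ap1}\\
[X_k]_z\prec\ell^C\nu_k.\label{ap2}
\end{gather}
\end{lemma}

\begin{proof}
Let $\|Z\|_2\le1$, and first let $z\in\DD_j^\varrho$. Put $K_i=K(E+\ii2^i\eta)$ and $s_i=s(Z,E+\ii2^i\eta)$ for those $i\ge0$ with $2^i\eta\le\varrho r_0$. Then $|G|\le C(1+\sum_iK_i)$, and the first bound in \eqref{ap1} follows from \eqref{Pa}.

For the largest $i$ we have $|s_i|\prec N^{-1/2}$ by Cauchy--Schwarz. So \eqref{holder} gives $|s_0|\prec\ell^3N^{-1/2}$. For $i\le i'$, using \eqref{holder} and $\Tr K_iK_{i'}\prec N/(2^i\eta)$,
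\[
\Tr Z^\circ K_iZ^\circ K_{i'}\le2\Tr(Z-s_i)K_i(Z-s_i)K_{i'}+2|s_0-s_i|^2\Tr K_iK_{i'}\prec\ell^7 .
\]
Diagonalizing $Z$ and using the bound on $\Lambda_{\x\x}$ gives $\Tr Z^2K_i\prec1$. Hence $\Tr(Z^\circ)^2K_i+\|Z^\circ\|_2^2\prec\ell^6$. Summing over $i,i'$ gives $[Z]_z^2\prec\ell^7$.

By \eqref{mono}, passing from $\eta_j$ to $\eta_{j+1}$ costs a factor $C\ell$ in each bound. By \eqref{pyth}, $s(Z)$ changes by at most $\ell^C/\|1\|_z\prec\ell^C\sqrt{\eta/N}$. This proves \eqref{ap1}.

For \eqref{ap2}, let $H^k:=H(a,u,Q\cup\mathcal N(k))$, which again belongs to our family. The argument above used $Z$ only through the bounds on $\Xi_Z$, $\Phi_Z$ and $\Tr Z^2K$. Their even moments are polynomials in $Z$. For the matrix $H^k$ and $Z=X_k/\nu_k$, \eqref{decor} lets us replace $X_k$ by $\tX_k$ in these moments. So, with very high probability,
\begin{equation}\label{minor}
[X_k]_{z,H^k}\le\ell^C\nu_k\qquad\text{for all }k\notin Q\text{ and }z\in\DD_{j+1}^{\varrho'},
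\end{equation}
where $\varrho'>\varrho$. We now argue deterministically on this event, halving $\eta$ at each step.

We claim that $[X_k]_z\le\ell^{C+1}\nu_k$ for all $k\notin Q$ and $|E-E_0|\le\varrho r_0$. This is trivial for $\eta\asymp1$. If it holds at height $2\eta$, then by \eqref{mono} it holds at height $\eta$ up to a factor $2$. Thus $X':=H^k-H$ satisfies $[X']_z\le\ell^{C+2}\theta$. Moreover
\[
H^k-(z+s(X'))=H-z+X'^\circ,\qquad|s(X')|\le\|X'\|=o(1).
\]
We apply Lemma~\ref{lem:pert} first to pass from $H$ to $H^k$, and then to pass back. This gives $|G_H(z)|\le C\log N\,|G_{H^k}(z+s(X'))|$. By \eqref{minor}, $[X_k]_z\le C\ell^C\nu_k\log N$, which proves the claim at height $\eta$.
\end{proof}

\section{Removing the Gaussian component}\label{sec:zag}

We compare $H$ and $H^+$ along the path $a\mapsto H(a,u,Q)$, using the expansion in Lemma~\ref{lem:cum}. We work on the event of very high probability on which Lemma~\ref{lem:apriori} holds. The complement contributes negligibly, since all derivatives of our observables are polynomially bounded. We absorb factors $N^{o(1)}$ into $\ell^C$ and write $\theta_1:=\ell^C\theta$. In this section a \emph{direction} is an independent copy of one of the $X_k$. By \eqref{ap1}, with very high probability every direction $X$ satisfies
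\[
[X]_z\le\theta_1,\qquad|s(X)|\le\theta_1/\sqrt N .
\]

\subsection{Moving the energy}

Let $h$ be a smooth cutoff that equals $1$ for $|E-E_0|\le\varrho r_0$ and is supported in $|E-E_0|<\varrho'r_0$. We regard $\phi:=h(E)\varphi$ as a function $\phi(H-E,E)$. The second argument records only the dependence through $h$ and $M_u$, which is smooth by Proposition~\ref{prop:MDE}. For a large integer $p$ put
\[
F(H):=\int|\phi(H-E,E)|^{2p}\,\dd E .
\]
Let $s(X)=s(X,E+\ii\eta)$ be computed from $H$. It is linear in $X$, and $|s(X)|\le\|X\|$. For $\|X\|=o(1)$ the substitution $E\to E+s(X)$ gives the identity
\begin{equation}\label{shift}
F(H+X)=\int\big|\phi\big(H-E+X^\circ,E+s(X)\big)\big|^{2p}\,\big(1+\partial_Es(X)\big)\,\dd E .
\end{equation}
The resolvent is now perturbed only by $X^\circ$. We write $\D^b\phi$ for a derivative of order $b$ of the map $X\mapsto\phi(H-E+X^\circ,E+s(X))$ at $X=0$. We write $\D_X\phi$ for the first derivative in the direction $X$.

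From \eqref{C} and the singular value decomposition, $\sum_k\tE|\Tr\tX_kR|^2\le\Delta\|R\|_1^2/N$. Applying this also to $R=K/\Tr K$, we obtain
\begin{equation}\label{flat}
\begin{gathered}
\sum_k\tE\,s(\tX_k)^2\le\frac\Delta N,\qquad
\sum_k\tE|\Tr\tX_k^\circ R|^2\le\frac{4\Delta}N\|R\|_1^2,\\
\sum_k\tE\|R\tX_k^\circ R'\|_2^2\le\frac{4\Delta}N\|R\|_2^2\|R'\|_2^2 .
\end{gathered}
\end{equation}
These hold for arbitrary $R,R'$ depending on $H$. Together with \eqref{elem} they show that
\begin{equation}\label{jac}
|\partial_Es(X)|\le\theta_1\text{ for every direction }X,\qquad t\sum_k\tE|\partial_Es(\tX_k)|^2\le\ell^C\gamma\le1 .
\end{equation}

\begin{lemma}[Comparison criterion]\label{lem:crit}
Let $\Psi\ge1/N$ be deterministic. Suppose that, with very high probability and uniformly along the path, there is a function $\sq\ge0$, depending on $H$ and $E$, such that for all fixed $b\ge1$, $d\ge3$ and all directions $Z_1,\dots,Z_b$,
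\begin{gather}
|\D_{Z_1}\cdots\D_{Z_b}\phi|\le C_b\max_i\sq(Z_i),\qquad\sq(Z_i)\le\Psi,\qquad t\sum_k\tE\,\sq(\tX_k)^2\le\Psi^2,\label{Z1}\\
t\,\Big|\sum_{\bk}\kappa_\bk[\D^d\phi]\Big|\le\Psi .\label{Z2}
\end{gather}
Here the sum and the cumulants $\kappa_\bk$ are as in \eqref{cum}. Then $|\varphi|\prec\Psi_0$ for $H^+$ implies $|\varphi|\prec\Psi_0+\ell\Psi$ for $H$.
\end{lemma}

\begin{proof}
We apply Lemma~\ref{lem:cum} to $F$ and compute all derivatives from \eqref{shift}.

The remainder involves copies as well as the summands $X_k$ themselves. By \eqref{ap2} and \eqref{elem}, each of them satisfies $[X]_z+|s(X)|+|\partial_Es(X)|\le\theta_1$. So the base point is admissible in \eqref{pertform}, and each derivative of the integrand in \eqref{shift} yields a factor $O(\theta_1)$. The remainder is therefore $O(N^{C_p}\theta_1^D)$, with $C_p$ independent of $D$. For large $D$ it is at most $N^{-3p}$.

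In a main term of order $d\ge3$, the Leibniz rule splits the $d$ derivatives into groups. Some number $r\ge1$ of groups act on factors $\phi$ or $\bar\phi$, and at most one single derivative acts on the Jacobian. If there is only one group, we use \eqref{Z2}. Otherwise we apply Cauchy--Schwarz in the sum over connected tuples to two of the groups, using the last bounds in \eqref{Z1} and \eqref{jac}. The other groups are bounded by $C\Psi$, or by $1$ for the Jacobian. In each case the sum is at most $t^{-1}N^{o(1)}\Psi^r|\phi|^{2p-r}$. The second order terms involving $Q$ obey the same bound, because there are only $N^{o(1)}$ of them.

By Young's inequality,
\[
t\,\Big|\frac{\dd}{\dd a}\E F\Big|\le\E F+C_p(\ell\Psi)^{2p}.
\]
The path has length $t/c_0$, so Gronwall's lemma gives $\E F(H)\prec(\Psi_0+\ell\Psi)^{2p}$. Since $\phi$ is $N^{O(1)}$-Lipschitz in $E$ and $p$ is arbitrary, Markov's inequality completes the proof.
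\end{proof}

\subsection{Derivatives of the observables}

Put $Y=Y(X):=|G|^{1/2}X^\circ|G|^{1/2}$, so that $\|Y\|_2=[X]_z$. A \emph{chain} is a trace
\[
\cC=\Tr B_1G_1\cdots B_qG_q ,
\]
where each $G_i$ is a resolvent of $H$ with $|G_i|\le C|G|$. We require that the matrices $\widehat B_i:=|G|^{1/2}B_i|G|^{1/2}$ have operator norm at most $\ell^C$, and that at least two of them have Hilbert--Schmidt norm at most $\ell^C$. By \eqref{ap1} we may take $B_i=Z^\circ$ or $B_i=\se:=\sqrt{\eta/N}$ for the latter. The constant $B_i=\eta$ satisfies the operator norm bound.

\begin{lemma}\label{lem:der}
Let $\varphi$ be $\x^*G\y$, or $\av{BG}$ with $\|B\|\le1$, or a fixed polynomial in chains. There is a seminorm $\alpha$, depending on $H$ and $z$, such that for all directions $X,Z_i$ and $b\ge2$,
\begin{gather}
|\D_X\varphi|\le\ell^C\alpha(X),\qquad|\D_{Z_1}\cdots\D_{Z_b}\varphi|\le C_b\ell^C\theta_1^{b-2}\max_i\alpha(Z_i)^2,\label{der1}\\
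\alpha(X)\le\theta_1,\qquad\eta\sum_k\tE\,\alpha(\tX_k)^2\le\ell^C,\qquad\eta\sum_k\tE|\D_{\tX_k}\varphi|^2\le\ell^C\gamma.\label{der2}
\end{gather}
For $\av{BG}$ one can take $\alpha(X)=N^{-1/2}\|Y|G|^{1/2}\|_2\le\theta_1\sqrt\gamma$, independently of $B$.
\end{lemma}

\begin{proof}
Write $G_i=|G|^{1/2}U_i|G|^{1/2}$ with $\|U_i\|\le C$. A chain becomes the trace of a cyclic word in the $\widehat B_i$ and $U_i$, and each derivative replaces one $U$ by $-UYU$. For $\x^*G\y$ the two Hilbert--Schmidt factors are $|G|^{1/2}\y$ and $\x^*|G|^{1/2}$. For $\av{BG}$ they are $N^{-1/2}|G|^{1/2}B$ and $N^{-1/2}|G|^{1/2}$.

The first derivative is a sum of terms $\Tr YR_1R_2$ with $\|R_i\|_2\le\ell^C$. In a higher derivative, the letters $Y$ cut the word into segments. If the two Hilbert--Schmidt factors lie in different segments, we attach each segment to the $Y$ preceding it. If they lie in the same segment, we split it between them and attach the two halves to the two neighbouring letters $Y$. All other letters $Y$ are bounded by $\theta_1$ in norm.

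This gives \eqref{der1} with $\alpha(X)=\sum_R\|YR\|_2$. The sum runs over a bounded list of matrices with $\|R\|_2\le1$, which depends neither on the directions nor on $b$. The bounds \eqref{der2} follow from \eqref{flat}, since $\|G\|\le1/\eta$ and $\|G\|_1\le\ell^CN$. Polynomials in chains are handled by the product rule. For $\av{BG}$ we bound $B$ by its norm and attach the first and last $Y$ to the two outer factors $|G|^{1/2}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:zag}]
We verify \eqref{Z1} and \eqref{Z2}, recalling that $t\le C\ell\eta$. A derivative acting on the second argument of $\phi$ produces a factor $s(X)$. We add $|s(X)|$ to $\alpha(X)$, which preserves all stated bounds on $\alpha$. Then the higher order bound in \eqref{der1} also holds for $\phi$, and $|\D_X\phi|\le|\D_X\varphi|+\ell^C|s(X)|$.

\emph{Case (i).} The matrix $Z^\bullet$ does not change when a constant is added to $Z$. So, before differentiating, we may replace $Z$ by the fixed matrix $Z^\circ$ computed at the base point. We have
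\[
Z^\bullet=\Tr(\se G\se G^*)\,Z-\Tr(ZG\se G^*)\,\se .
\]
Hence $\Xi_Z=\Tr Z^\bullet G\se G$ and $\Phi_Z$ are polynomials in chains. So is the integrand in
\begin{equation}\label{Tav}
\cT/\theta=\int\Tr\big(Z_1^\bullet GZ_2^\bullet GZ_3^\bullet G\eta G\big)\,\dd\mu(Z_1,Z_2,Z_3).
\end{equation}
Here $\mu$ is a deterministic measure on triples with $\|Z_i\|_2\le1$, of total mass $(N\theta)^{-1}\sum_\bk\E\,\nu_{k_1}\nu_{k_2}\nu_{k_3}\prec1$. Stochastic domination of polynomially bounded quantities is preserved under such averages. Thus Lemma~\ref{lem:der} applies to all five observables; for \eqref{Tav} we average $\alpha^2$ over $\mu$. Take
\[
\sq(X)=\ell^C\big(|\D_X\phi|+\theta\alpha(X)\big).
\]
Then \eqref{der2} gives \eqref{Z1} with $\ell^C\psi$ in place of $\Psi$. The left hand side of \eqref{Z2} is at most $\ell^C\theta_1^{d-2}\le\ell^C\theta$.

\emph{Case (ii).} Let $\omega(R,R'):=N^{-1}\sum_k\tE\,\overline{\Tr\tX_kR}\,\Tr\tX_kR'$ and $\|R\|_\omega^2:=\omega(R,R)$. Then
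\begin{equation}\label{omega}
\Omega=\|G\|_\omega^2,\qquad\|R\|_\omega\le\sqrt\Delta\,\|R\|_1/N .
\end{equation}
By duality $\omega(G,R)=\sqrt{\Delta\Omega}\,\av{BR}$ for some $B$ with $\|B\|\le1$. Keeping $B$ fixed, we find
\[
\D^b\Omega=2\sqrt{\Delta\Omega}\,\re\av{B\,\D^bG}+\sum\omega(\D^{b'}G,\D^{b''}G),
\]
where the sum is over the splittings of the derivatives into two nonempty groups. The first term is covered by case (i), with the extra factor $\Psi_1^{1/2}$. For the sum we use \eqref{omega} and the last assertion of Lemma~\ref{lem:der}, which gives $\alpha\le\ell^C\psi^2$. The sum is at most $C_b\ell^C\psi^2\alpha$ for $b\ge2$, and at most $C_b\ell^C\psi^2\alpha^2$ for $b\ge3$. Since $\psi^2\le\Psi_1^{1/2}\psi$, both conditions hold with $\ell^C\Psi_1^{1/2}\psi$.

\emph{Case (iii).} Now $\alpha\le\theta_1\sqrt\gamma$, so we may take
\[
\sq(X)=\ell^C\big(|\av{X^\circ G^2}|+|s(X)|+\theta\sqrt\gamma\,\alpha(X)\big)\le\ell^C\psi^2 .
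\]
Cauchy's formula on a circle of radius $\eta/2$ and \eqref{Pb} give $\|G^2\|_\omega^2\prec\ell^{C_2}\psi^2/\eta^2$. Also $\sum_k\tE\,s(\tX_k)^2\le\Omega/(N\av K^2)$. Therefore
\[
t\sum_k\tE\,\sq(\tX_k)^2\prec\ell^{C+C_2}\gamma\psi^2\le\ell^{C+C_2}\psi^4,
\]
which is \eqref{Z1}.

For $d\ge4$ the left hand side of \eqref{Z2} is at most $\ell^C\theta^2$. For $d=3$, the terms in which a derivative acts on the second argument of $\phi$ contribute at most $\ell^C\theta/\sqrt N\le\ell^C\theta^2$. Third cumulants equal third moments. So the remaining term is $-6th(E)\cT/(\eta\av K^3)$, up to the $N^{o(1)}$ triples that meet $Q$. These contribute at most $\ell^C\theta^3$. Now \eqref{Pa} gives \eqref{Z2}.
\end{proof}

\subsection{The global scale}

\begin{proof}[Proof of Proposition~\ref{prop:global}]
Here $\|G\|\le C\ell$. For $a=1$ the matrix \eqref{family} is Gaussian. By \cite[Theorem 2.8]{BBvH}, a self-adjoint Gaussian matrix $H$ satisfies
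\begin{equation}\label{BBvH}
\|\E G-\widetilde M\|\le\|\mathrm{Cov}(H)\|\,\|\E(H-\E H)^2\|\,\eta^{-5}.
\end{equation}
Here $\widetilde M$ is the expected resolvent of the associated semicircular model, which solves the MDE of $H$ \cite{HT}. In our case the right hand side is $O_\prec(\theta^2\eta^{-5})$. The matrix $\widetilde M$ equals $M_u$ at the matrix spectral parameter $z-\frac{(2-\beta)u}N\widetilde M^T$. By Cauchy's estimate, $\|\widetilde M-M_u(z)\|\le C/(N\eta^3)$. Gaussian concentration shows that $\x^*G\y$ and $\av G$ fluctuate by $O_\prec(N^{-1/2}\eta^{-2})$ and $O_\prec(\theta N^{-1/2}\eta^{-2})$, respectively. This proves \eqref{global} for $a=1$.

For general $a$ we repeat the proof of Lemma~\ref{lem:crit} with $t=1$, $s=0$ and $F=|\varphi|^{2p}$. No energy integral is needed, and the singularity $(1-a)^{-1/2}$ of the remainder is integrable.

For $\varphi=\Lambda_{\x\y}$, the bounds \eqref{der1} and \eqref{der2} hold with $\alpha(X)=\|XG^*\x\|+\|XG\y\|$ and with $\eta$ replaced by $1$. So we may take $\Psi=\ell^C\theta$.

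For $\varphi=(1+\eta)\Lambda$, the last bound in \eqref{C} gives $\sum_k\tE|\D_{\tX_k}\varphi|^2\le\ell^C\theta^2/N$, and $|\D_X\varphi|\le\ell^C\theta/\sqrt N$. For $b\ge2$ we have $|\D^b\varphi|\le C_b\ell^C\theta_1^{b-2}\max_i\|Z_i\|_2^2/N$. The third order sum in \eqref{Z2} is at most $\ell^C(\chi+\theta^3)$ by the definition of $\chi$. So we may take $\Psi=\ell^C(\chi+\theta^2)$. This proves \eqref{global}.

The remaining bounds at level $1$ are deterministic. We have $\|Z^\bullet\|_2\le2/\eta$, so $|\Xi_Z|\le2\eta^{-5/2}$ and $\Phi_Z\le4\eta^{-4}$. By \eqref{C}, $\Omega\le\Delta\theta^2\eta^{-2}$. In $\cT$ we expand each $\tX^\bullet$. The term with no factor $\av{\tX K}$ is at most $\ell^C\chi$, up to a negligible error. The others are $O_\prec(\ell^C\theta/\sqrt N)$.
\end{proof}

\section{Adding the Gaussian component}\label{sec:zig}

This section proves Proposition~\ref{prop:zig}. Here $\eta:=\eta_{j+1}$ serves as a unit, and $\gamma,\psi,\se$ refer to this value. At the new heights between $(1-\varrho)\eta_{j+1}$ and $\eta_j$, this changes them only by factors $\ell^{O(1)}$.

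Let $\sU_\tau$ be a matrix Brownian motion with covariance $\tau\Sigma_\sU$. For $z\in\DD_{j+1}^\varrho$ and $0\le\tau\le t$ put
\[
H_\tau:=H(a+t/c_0,u+t,Q)+\sU_\tau,\qquad z_\tau:=z+(t-\tau)m_u(z),\qquad G:=(H_\tau-z_\tau)^{-1}.
\]
Every $H_\tau$ belongs to our family, so \eqref{ap1} applies at each time. The matrix $H_t$ has the law of $H^+$. Since $\im z_0\ge\eta_j$, the bounds \eqref{P} apply at time $0$. Moreover $M_{u+t}(z_0)=M_u(z)$ by \eqref{subord}. With $\Lambda_\tau:=\av G-m_u(z)$, It\^o's formula gives
\begin{equation}\label{ito}
\dd G=-G\,\dd\sU\,G+\Big(\Lambda_\tau G^2+\frac{2-\beta}NG^3\Big)\dd\tau .
\end{equation}
The quadratic variation of $\Tr R\,\dd\sU$ is at most $2N^{-1}\|R\|_2^2\,\dd\tau$. We bound martingales by the Burkholder--Davis--Gundy inequality, and we use $t\le C\ell\eta$ throughout. Put $\Lambda_*:=\sup_\tau|\Lambda_\tau|$.

Consider a chain $\cC$ whose matrices $B_i$ are constant in time and of the types $Z$, $\se$, $\eta$, with $\|Z\|_{z_\tau}\prec\ell^C$ and at most one factor $\eta$. Let $P_{ii'}=G_iB_{i+1}\cdots B_{i'}G_{i'}$, with indices read cyclically. We claim that
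\begin{equation}\label{chain}
\dd\cC=\frac1N\sum_{i<i'}\Tr P_{ii'}\,\Tr P_{i'i}\,\dd\tau+\dd\mathcal E,\qquad\sup_\tau|\mathcal E|\prec\ell^C(\sqrt\gamma+\Lambda_*).
\end{equation}
Indeed, the martingale has quadratic variation at most $\ell^C\dd\tau/(N\eta^2)$. The drift in \eqref{ito} contributes at most $\ell^C(\Lambda_*+\gamma)\dd\tau/\eta$. For $\beta=1$ there are also the covariations $N^{-1}\Tr P_{ii'}^TP_{i'i}$. Here $\|P\|_2\le\ell^C/\eta$ if $P$ contains $Z$ or $\se$. Otherwise $P=\eta G^2$ and $\|P\|_2\le\ell^C\sqrt{N/\eta}$. So these terms are at most $\ell^C\sqrt\gamma/\eta$. If the chain contains resolvents along two characteristics, $\Lambda_*$ refers to both.

\medskip\noindent\emph{Step 1: the trace.} Let $g:=\av{G^2}$. Cauchy's formula at time $0$ gives $t|g_0|\prec t+\ell^{C_1}\psi$. By \eqref{ito},
\[
\dd\Lambda_\tau=g\Lambda_\tau\,\dd\tau+\dd\mathcal E',\qquad\sup|\mathcal E'|\prec\ell^C\gamma,
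\]
because the martingale has quadratic variation at most $\ell^C\dd\tau/(N^2\eta^3)$. Applying \eqref{chain} to $\eta g=\Tr\se G\se G$ gives $\dd(\eta g)=g\cdot\eta g\,\dd\tau+\dd\mathcal E$.

Stop both processes when $t|g|$ reaches $1$. Up to that time Gronwall's lemma gives
\begin{equation}\label{zigav}
\Lambda_*\prec|\Lambda_0|+\ell^C\gamma,\qquad t\sup|g|\prec t+\ell^{C+C_1}\psi .
\end{equation}
So with very high probability the stopping does not occur, and \eqref{zigav} holds on $[0,t]$. This proves both bounds on $\Lambda$. It also gives $\av K\asymp1$ at all times, and $\sup|\mathcal E|\prec\psi':=\ell^{C+C_1}\psi$. In what follows the exponent $C$ in $\psi'$ may grow from line to line.

\medskip\noindent\emph{Step 2: $\Lambda_{\x\y}$ and $\Omega$.} The martingale part of $\x^*G\y$ has quadratic variation at most $\ell^C\dd\tau/(N\eta^2)$. So does the martingale part of $G$ in the Hilbert seminorm $\|\cdot\|_\omega$, since by \eqref{C}
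\[
N^{-2}\sum_k\tE\|G\tX_kG\|_2^2\le\Delta N^{-3}\|G\|_2^4 .
\]
By \eqref{ap1} and \eqref{omega}, both drifts are at most $\ell^C(\Lambda_*+\gamma)/\eta$. Hence $\x^*G\y$ and $\Omega^{1/2}$ change by $O_\prec(\psi')$. This suffices if $C_2$ is large compared with $C_1$.

\medskip\noindent\emph{Step 3: centering.} Let $\|Z\|_2\le1$, and let $Z_0$ be the matrix $Z^\circ$ at time $0$. Put $T_\tau:=\Tr Z_0G$, so that $\im T_0=0$. As long as $|\im T_\tau|\le\sqrt{N\eta}$, \eqref{pyth} and \eqref{ap1} give $\|Z_0\|_{z_\tau}\prec\ell^C$. Up to that time, \eqref{ito} and \eqref{elem} give $|T_\tau-T_0|\prec\psi'\sqrt{N\eta}$. So the threshold is not reached, and for all $\tau$,
\begin{equation}\label{center}
\|Z_0\|_{z_\tau}\prec\ell^C,\qquad\|Z_0-Z^\circ\|_{z_\tau}\prec\psi' .
\end{equation}
Thus \eqref{chain} applies to chains containing $Z_0$. Replacing $Z_0$ by $Z^\circ$ at the final time changes a chain by $O_\prec(\psi')$.

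\medskip\noindent\emph{Step 4: $\Xi$ and $\cT$.} For $\cC=\Tr Z_0G\se G$ the sum in \eqref{chain} equals $g\,\cC$. For the chain in \eqref{Tav}, with each $Z_i^\bullet$ replaced by $(Z_i)_0$, the cut that isolates $G\eta G$ also gives $g\,\cC$. In every other cut, one trace contains a single matrix $Z_i$ and is at most $\ell^C\sqrt{N/\eta}$ by \eqref{elem}. The other trace contains two and is at most $\ell^C/\eta$. These cuts therefore contribute $O_\prec(\ell^C\sqrt\gamma)$ and can be included in $\mathcal E$.

The coefficient $g$ is the same for all triples, so the equation can be averaged over $\mu$. We now use $\int|g|\,\dd\tau\le1$, $\av K\asymp1$ and $\im z\le\im z_0$. Gronwall's lemma gives
\[
|\Xi_Z(t)|\prec|\Xi_Z(0)|+\psi',\qquad|\cT(t)|\prec|\cT(0)|+\theta\psi' .
\]

\medskip\noindent\emph{Step 5: $\Phi$.} Assume \eqref{Pa} at level $j+1$. Let $z'_\tau$ be the characteristic that ends at $z'=\re z+\ii\eta'$, and let $G'$ be the resolvent along it. By Proposition~\ref{prop:MDE}, $z'_\tau-z_\tau=(z'-z)(1+O(t))$. The segment from $z_\tau$ to $z'_\tau$ is therefore almost vertical, and $|G'|\le C|G|$.

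The quantity $\Tr Z_0KZ_0K'$ is a combination of four chains $\Tr Z_0G_1Z_0G_2$, with $G_1\in\{G,G^*\}$ and $G_2\in\{G',G'^*\}$. For each of them the sum in \eqref{chain} is $N^{-1}(\Tr Z_0G_1G_2)^2$. We claim that
\begin{equation}\label{split}
|\Tr Z_0G_1G_2|\prec\ell^3\sqrt{N/\eta}.
\end{equation}
By \eqref{center} we may replace $Z_0$ by $Z^\circ=Z-s(Z,z_\tau)$. Let $f(w):=\Tr Z^\circ(H_\tau-w)^{-1}$. For $w$ on the segment,
\[
f'(w)=\Tr\big(Z-s(Z,w)\big)(H_\tau-w)^{-2}+\big(s(Z,w)-s(Z,z_\tau)\big)\Tr(H_\tau-w)^{-2}.
\]
The bound on $\Xi_Z$ and \eqref{holder} give $|f'(w)|\prec\ell^3\sqrt{N/\im w}$. Since $f(z_\tau)$ is real, the resolvent identity shows in all four cases that
\[
|\Tr Z^\circ G_1G_2|\le\frac{|f(z_\tau)-f(z'_\tau)|}{|z_\tau-z'_\tau|},
\]
read as $|f'(z_\tau)|$ if $z'=z$. This proves \eqref{split}.

Hence $\Tr Z_0KZ_0K'$ changes by $O_\prec(\ell^6t/\eta+\psi')=O_\prec(\ell^7)$. At time $0$ we have $K(z'_0)\le CK(\re z_0+\ii\im z'_0)$, so its initial value is $O_\prec(\ell^7)$ by \eqref{Pc} at level $j$. This completes the proof of Proposition~\ref{prop:zig}.\qed

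\section{Rigidity, bulk universality and optimality}\label{sec:cor}

Since $\delta$ is arbitrary, the bounds \eqref{P}, \eqref{ap1} and \eqref{ap2} now hold without the powers of $\ell$, for $\eta\ge N^{-1+\eps}$ and any fixed $\eps>0$. This applies to all matrices $H(a,u,\emptyset)$ with $a\le N^{-1/2}$. By \eqref{mono}, also $\av{|G(E+\ii/N)|}\prec1$.

\subsection{Delocalization and rigidity}

Corollary~\ref{cor:deloc} follows from $|\x^*\mathbf u_i|^2\le\eta\,\x^*K(\lambda_i+\ii\eta)\x$ with $\eta=N^{-1+\eps}$.

For Corollary~\ref{cor:rig}, let $\eta_*=N^{-1+\eps}$. Since $\int_{\eta_*}^\infty\re(x-E-\ii\eta)^{-1}\dd\eta=\arctan\frac{x-E}{\eta_*}$, we have
\[
\frac1N\#\{i:\lambda_i\le E\}=\frac12-\frac1\pi\int_{\eta_*}^\infty\re\av{G(E+\ii\eta)}\,\dd\eta+O\big(\eta_*\av{|G(E+\ii\eta_*)|}\big).
\]
The same formula holds for $\int_{-\infty}^E\rho$ and $m_0$, with error $O(\eta_*\log N)$. We compare the two integrals by \eqref{main} for $\eta\le\eta_1$, and by \eqref{global} for $\eta_1\le\eta\le N^3$. The tails are $O_\prec(N^{-2})$, because $\|H\|\prec\sqrt N$. So the two distribution functions differ by $O_\prec(L^2/N)$ throughout the bulk. As $\rho\ge\kappa/2$ near $E$, the corollary follows.\qed

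\subsection{Bulk universality}

Put $\xi=\eps_0/8$ and $t=N^{-1+\xi/2}$. The matrix $H(t/c_0,0,\emptyset)$ has the law of $V+\sqrt t\,\sU$, where $V=H(t/c_0,t,\emptyset)$ is independent of $\sU$.

We use \cite[Theorem 2.2]{LSY} and the remark following it for $\beta=2$. Suppose that $\|V\|\le N^C$ and that $c\le\im m_V(E+\ii\eta)\le C$ for $|E-E_0|\le N^{-1/4}$ and $N^{-1+\xi/4}\le\eta\le10$. Here $m_V$ is the Stieltjes transform of the empirical spectral measure of $V$. The theorem then gives Corollary~\ref{cor:univ} for $V+\sqrt t\,\sU$, with $\rho(E_0)$ replaced by the density of the free convolution of that measure with the semicircle law of variance $t$.

By \eqref{Pa}, $V$ satisfies these hypotheses with very high probability. Let $z=E_0+\ii\eta$ with $\eta\downarrow0$. On a disc of radius $ct$ around $z+tm_0(z)$ we have $m_V=m_t+O(N^{-c})$ and $m_t'=O(1)$. By \eqref{subord} and Rouch\'e's theorem, the subordination equation $\omega-tm_V(\omega)=z$ has a solution within $O(tN^{-c})$ of the center. So the free convolution density is $\rho(E_0)+O(N^{-c})$, and the difference in normalization is immaterial.

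It remains to compare $H(a,0,\emptyset)$ for $0\le a\le t/c_0$. We use the Helffer--Sj\"ostrand formula with almost analytic extensions of infinite order. It reduces the comparison to the functions $F=\prod_{i\le p}\av{G(w_i)}$ with $|w_i-E_0|\le C/N$, and it allows us to lose any fixed power of $(N|\im w_i|)^{-1}$. We suppress these powers. From now on $H=H(a,0,\emptyset)$, and the factor $\sqrt{1-a}$ is included in $X_k$.

Let $\eta_*=N^{-1+\xi}$, $s_*(Z,E):=s(Z,E+\ii\eta_*)$ and $\sigma(Z):=N|s_*(Z,E_0)|$. Fix a label $k$. Let $Z$ range over the matrices $X_l,\tX_l$ with $l$ within two steps of $k$. Let $\nu$ be the sum of the corresponding $\nu_l$ and of their copies, and let $\sigma$ be the sum of the $\sigma(Z)$. Let $X'$ be a combination of these matrices with coefficients in $[-1,1]$.

By \eqref{elem}, $|\partial_Es_*(Z,E)|\prec\nu$. Hence there is an energy $E'$ with
\begin{equation}\label{Eprime}
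E'+s_*(X',E')=E_0,\qquad N|E'-E_0|\le2\sigma,\qquad N|s_*(Z,E')-s_*(Z,E_0)|\prec\nu\sigma .
\end{equation}
Then $H+X'-E_0=H-E'+(X'-s_*(X',E'))$. By \eqref{mono}, the last bracket has norm $O_\prec(N^\xi\nu)$ in $\|\cdot\|_{E'+\ii/N}$. Lemma~\ref{lem:pert} gives
\[
\mathcal G:=|G_{H+X'}(E_0+\ii/N)|\le C\log N\,|G_H(E'+\ii/N)| .
\]
Thus $\av{\mathcal G}\prec1$ and $\|\mathcal G^{1/2}Z\mathcal G^{1/2}\|\prec y:=N^\xi\nu+\sigma$. So the derivatives of $F$ of order $b$ at $H+X'$, in directions $Z$, are $O_\prec(y^b)$.

We now use the usual Stein decomposition for a dependency graph \cite{BR}. Let $S_k=\sum_{l\sim k}X_l$ and $H^k=H-S_k$. Let $H^{kk}$ be $H$ with all summands within two steps of $k$ removed. By \eqref{decor}, up to a negligible error,
\begin{align*}
-2(1-a)\frac{\dd}{\dd a}\E F={}&\sum_k\E\big[\partial_{X_k}F(H)-\partial_{X_k}F(H^k)-\partial_{X_k}\partial_{S_k}F(H^{kk})\big]\\
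&+\sum_k\E\big[\partial_{\tX_k}\partial_{\widetilde S_k}F(H^{kk})-\partial_{\tX_k}\partial_{\widetilde S_k}F(H)\big].
\end{align*}
Each bracket is bounded both by second and by third derivatives. It is therefore $O_\prec(\min(y^2,y^3))=O_\prec(N^{3\xi}\nu^3+\sigma^2)$. We obtain
\begin{equation}\label{gft}
\Big|\frac{\dd}{\dd a}\E F\Big|\prec N^{1+3\xi}\theta+\mathcal V,\qquad\mathcal V:=\sum_k\E\big[\sigma(X_k)^2+\sigma(\tX_k)^2\big].
\end{equation}

By \eqref{Pb}, $\sum_k\E\,\sigma(\tX_k)^2\prec N(\theta^2+N^{-\xi})$. To treat $\sigma(X_k)$, let $K^k=\im G_{H^k}(E_0+\ii\eta_*)$ and take $X'=-S_k$ in \eqref{Eprime}. We compare $K^k$ with $K(E'+\ii\eta_*)$ by \eqref{pertform}. This gives
\[
|\Tr(Z-s_*(Z,E'))K^k|\prec\nu^2,\qquad|\Tr K^k-\Tr K(E'+\ii\eta_*)|\prec\nu\sqrt{N/\eta_*}\ll N .
\]
So $|\Tr ZK^k|$ and $\sigma(Z)$ are comparable, up to an additive error $O_\prec(\nu^2+\nu\sigma)$. By \eqref{decor}, $\E|\Tr X_kK^k|^2$ and $\E|\Tr\tX_kK^k|^2$ differ negligibly. Summing over $k$ yields
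\[
\mathcal V\prec N(\theta^2+N^{-\xi})+\theta^2\mathcal V,
\]
and the last term can be absorbed. Integrating \eqref{gft} over $0\le a\le t/c_0$ gives a total change of $O_\prec(N^{-\xi/2})$. This proves Corollary~\ref{cor:univ}.\qed

\subsection{Proof of Theorem~\ref{thm:opt}}

Split the indices into intervals of length $L$, each related only to itself, and put $\theta=L/\sqrt N$. For each pair $k=\{I,J\}$, choose independent unit vectors $\mathbf v_k,\mathbf w_k$ supported on $I$ and $J$. Each is a uniformly chosen normalized row of an $L\times L$ Hadamard matrix, multiplied by a random sign. Let $\zeta_k$ be Bernoulli with parameter $q$, take all these variables independent, and set
\[
X_k:=\frac{\theta\,\zeta_k}{\sqrt{q(1+\delta_{IJ})}}\,\big(\mathbf v_k\mathbf w_k^T+\mathbf w_k\mathbf v_k^T\big),\qquad H:=\sum_kX_k .
\]
We have $\E\,\mathbf v_k\mathbf v_k^T=1_I/L$, so $H$ has the covariance of the GOE and $M=m+O(1/N)$ is a scalar matrix. Assumptions {\bf B1} and {\bf B2} are clear.

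For (i), take $q=\min(1,c^2/16)$. There are at most $N/c^2$ pairs, so the expected rank of $H$ is at most $N/8$. Markov's inequality gives the claim.

For (ii), take $q=1$. Fix $k=\{I,J\}$ with $I\ne J$, and let $\x,\y$ be possible values of $\mathbf v_k,\mathbf w_k$. Let $H^\pm$ be $H$ with $X_k$ replaced by $\pm\theta(\x\y^T+\y\x^T)$. Each has the law of $H$ conditioned on an event of probability $1/(4L^2)$, and therefore satisfies \eqref{main}. So with very high probability
\[
\x^T(G^+-G^-)\y=-2\theta\,\x^TG^+(\x\y^T+\y\x^T)G^-\y=-2\theta\,(m^2+o(1)).
\]
For one of the two signs, $|\x^TG^\pm\y|\ge c\theta$ with probability at least $1/3$. Since $\x^TM\y=0$, the first assertion follows.

For the second, apply Lemma~\ref{lem:cum} to $F=\av G$ and $H(a,0,\emptyset)$, $0\le a\le1$. Odd cumulants vanish, and the terms of order six and higher are $O_\prec(\theta^4)$. In fourth order, $\partial_X^4F=24\av{(GX)^4G}$. By \eqref{global} and Cauchy's formula, the matrix elements of $G$ and $G^2$ between independent vectors are those of $m$ and $m'$, up to $O_\prec(\theta)$.

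Let $I\neq J$. The fourth moment then contributes $\Tr(G\tX_k)^4G=2\theta^4(m^3m'+o(1))$. The three pairings in the cumulant involve two independent copies of $X_k$. Their ranges are orthogonal with probability at least $1-2/L$, so the pairings contribute $o(\theta^4)$. There are $(1+o(1))N/(2\theta^2)$ pairs with $I\ne J$, and the pairs with $I=J$ are of lower order. Hence
\[
\frac{\dd}{\dd a}\E\av G=-2(1-a)\theta^2m^3m'+o(\theta^2),
\]
up to the integrable remainder. At $a=1$, \eqref{BBvH} gives $\E\av{G-M}=O(1/N)=o(\theta^2)$. Integration over $a$ completes the proof.\qed

\appendix
\section{Appendix}

For a $d$-linear form $T$, let $\kappa_\bk[T]$ be its contraction with the joint cumulant tensor of $X_{k_1},\dots,X_{k_d}$. By the moment--cumulant formula, $\kappa_\bk[T]$ is a bounded linear combination of terms $\tE\,T(Z_1,\dots,Z_d)$. Here $Z_i$ has the law of $X_{k_i}$ and is taken from one of $d$ independent copies of the whole family. Multivariate expansions of the following type were developed in \cite{EKS}.

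\begin{lemma}[Cumulant expansion]\label{lem:cum}
Let $F$ be smooth, with each derivative bounded by a power of $N$. Let $H_a=H(a,u,Q)$ and fix $D\ge3$. Then
\begin{equation}\label{cum}
\begin{split}
\frac{\dd}{\dd a}\E F(H_a)={}&-\sum_{d=3}^D\frac{(1-a)^{d/2-1}}{2(d-1)!}\sum_\bk\E\,\kappa_\bk[\nabla^dF(H_a)]\\
&+\frac12\sum_{k\sim l,\ \{k,l\}\cap Q\ne\emptyset}\E\,\partial_{\tX_k}\partial_{\tX_l}F(H_a)+\frac{\mathcal R}{\sqrt{1-a}},
\end{split}
\end{equation}
where $\bk$ runs over the connected $d$-tuples outside $Q$. Up to a negligible error,
\[
|\mathcal R|\le N^{2+o(1)}\sup\E\,\big|\partial_{Z_0}\cdots\partial_{Z_D}F(H_a-vX_{\mathcal B})\big| .
\]
The supremum is over $v\in[0,1]$, over the sets $\mathcal B$ of labels outside $Q$ within $D$ steps of a given label, and over matrices $Z_i$ that are summands $X_l$ with $l\in\mathcal B$ or independent copies of them. Here $X_{\mathcal B}=\sum_{l\in\mathcal B}X_l$.
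\end{lemma}

\begin{proof}
The Gaussian part contributes $\frac12\sum_{k,l}\E\,\partial_{\tX_k}\partial_{\tX_l}F$ to the derivative. The other part contributes $-\frac12(1-a)^{-1/2}\sum_{k\notin Q}\E\,\partial_{X_k}F$.

Fix $k$, let $\mathcal B$ be the ball around it, and put $H^0=H_a-\sqrt{1-a}\,X_{\mathcal B}$. Expand $\partial_{X_k}F(H_a)$ around $H^0$ to order $D-1$. In coordinates, the resulting terms are $\E[x_0x_1\cdots x_i\,g]$ with $i\le D-1$. Here $x_0$ is an entry of $X_k$, each other $x_{i'}$ is an entry of some $X_l$ with $l\in\mathcal B$, and $g$ is a function of $H^0$. Sorting the moment--cumulant formula by the block that contains $x_0$, we get
\[
\E[x_0x_1\cdots x_i\,g]=\sum_{S\subset\{1,\dots,i\}}\Big(\kappa(x_0,x_S)\,\E\Big[g\prod_{i'\notin S}x_{i'}\Big]+\kappa(x_0,x_S,g)\,\E\prod_{i'\notin S}x_{i'}\Big).
\]
Among the labels that occur, the connected component of $k$ lies within $D-1$ steps of $k$. So it is not related to any label on which $g$ depends, and $\kappa(x_0,x_S,g)$ is negligible by \eqref{decor}.

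In the first sum, the factors outside $S$ rebuild the Taylor expansion of $\nabla^{|S|+1}F(H_a)$ around $H^0$. The errors are remainders of total order $D+1$ of the stated form. Disconnected tuples are negligible. The term $S=\emptyset$ vanishes, and the terms $|S|=1$ cancel the Gaussian contribution except for the pairs that meet $Q$.
\end{proof}

\begin{lemma}[Small perturbations]\label{lem:pert}
Let $H,X$ be self-adjoint, $\|H\|+|z|\le N^C$ and $\eta\ge1/N$. Put $U=G|G|^{-1}$ and $Y=|G|^{1/2}X|G|^{1/2}$. If $\|Y\|\le1/2$, then
\begin{equation}\label{pertform}
G_{H+X}(z)=|G|^{1/2}(U^*+Y)^{-1}|G|^{1/2},\qquad\|(U^*+Y)^{-1}\|\le2,
\end{equation}
and $|G_{H+X}(z)|\le C\log N\,|G(z)|$.
\end{lemma}

\begin{proof}
The identity is immediate, and the norm bound holds because $U$ is unitary. By \eqref{mono}, the hypothesis also holds at $z_i=E+\ii2^i\eta$ for all $i\ge0$. Hence $\im G_{H+X}(z_i)\le2|G(z_i)|$. The spectral theorem now gives
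\[
|G_{H+X}(z)|\le C\sum_{i\ge0}\im G_{H+X}(z_i)\le C\sum_{i\ge0}|G(z_i)|\le C\log N\,|G(z)| .\qedhere
\]
\end{proof}

\end{document}
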